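\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts,times,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{set}[thm]{Setting}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\bQ{\mathbb Q}
\def\bZ{\mathbb Z}
\def\bP{\mathbb P}
\def\bA{\mathbb A}
\def\bC{\mathbb C}
\def\qp{{\bQ_p}}
\def\fS{\mathfrak S}
\def\fT{\mathfrak T}
\def\cD{\mathscr D}
\def\CH{{\sf CH}}
\def\Hom{{\sf Hom}}
\def\End{{\sf End}}
\def\uHom{\underline{\sf Hom}}
\def\Spec{{\sf Spec}}
\def\Ker{{\sf Ker}}
\def\Coker{{\sf Coker}}
\def\reg{{\sf reg}}
\def\cl{{\sf cl}}
\def\id{{\sf id}}
\def\tr{{\sf tr}}
\def\gr{{\sf gr}}
\def\crys{{\sf crys}}
\def\st{{\sf st}}
\def\htriv{{\sf hom}}
\def\MW{{\sf MW}}
\def\bB{\mathbf B}
\def\bfC{\mathbf C}
\def\bI{\mathbf I}
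\def\bJ{\mathbf J}
\def\ol#1{\overline{#1}}
\def\lra{\longrightarrow}

\begin{document}
\title[Regulators and the monodromy-weight conjecture]{The image of $p$-adic regulators on cycles \\ and the monodromy-weight conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Bloch and Kato conjecture that $p$-adic regulators send homologically trivial cycles into the finite part of Galois cohomology. This is known to follow from the monodromy-weight conjecture. We prove the converse, for every residue characteristic and every coefficient prime, so that the two conjectures are equivalent. The main step realizes the extension classes of a Gysin sequence by explicit algebraic cycles, without the standard conjectures.
\end{abstract}
\maketitle

\section{\bf Introduction}

Let $p$ be a prime number and let $V$ be a projective smooth variety over a field $F$ of characteristic zero. On the Chow group of homologically trivial cycles there is the $p$-adic regulator, or Abel-Jacobi map,
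\[ \reg_p : \CH^r(V)_\htriv \lra H^1(F,H^{2r-1}(\ol V,\qp(r))). \]
When $F$ is a number field, Bloch and Kato predict that its image lies in the finite part $H^1_f$ and spans it (\cite{BK} Conjecture 5.3). This paper is about the first half of the prediction, which is needed in order to regard cycles as elements of a Selmer group. It is a condition at each finite place of $F$, and it is known at the places of good reduction. At a bad place of residue characteristic $\ell$, the general results rest on the monodromy-weight conjecture (\cite{D2}, \cite{Mo}; see Definition \ref{def:pure} for the terminology):
\begin{quote}
$\MW(\ell,p)$: {\it For every proper smooth variety $V$ over a finite extension of $\bQ_\ell$ and every $i$, the Galois representation $H^i(\ol V,\qp)$ is monodromy-pure of weight $i$.}
\end{quote}
We allow $\ell=p$. In that case this is Mokrane's conjecture on log crystalline cohomology for reductions of projective strictly semistable schemes, by \cite{Ts} and \cite{dJ}. The conjecture is known in dimension at most two (\cite{RZ}, \cite{Mo}, \cite{dJ}) and for special classes of varieties, such as $p$-adically uniformized varieties \cite{It}, complete intersections in toric varieties (\cite{Sch}, \cite{BKV}) and hyper-K\"ahler varieties \cite{IZ}.

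That $\MW(\ell,p)$ puts the image of $\reg_p$ into the finite part is classical for $\ell \ne p$ (cf.\ \cite{Be1} \S2.2) and is a theorem of Nekov\'a\v r for $\ell=p$ (\cite{Ne} Theorem 3.1). Sato \cite{S2} extended this to the integral part of higher $K$-groups for $r \le p-2$, again under the monodromy-weight conjecture. The hypothesis looks much stronger than the conclusion: it concerns all Frobenius eigenvalues in all degrees, while the conclusion concerns only the classes of algebraic cycles. One would therefore like to remove it. Our main result is that, for cycles, removing the hypothesis is the same as proving it.

\begin{thm}[{\bf \S\ref{sect:proof}}]\label{thm:main}
Let $\ell$ and $p$ be prime numbers, possibly equal. The following are equivalent.
\begin{enumerate}
\item[(1)] $\MW(\ell,p)$ holds.
\item[(2)] For every projective smooth variety $V$ over a finite extension $K$ of $\bQ_\ell$ and every $r$, the Euler factor of $H^{2r-1}(\ol V,\qp)$ has no pole at $s=r$.
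\item[(3)] For all $K$, $V$ and $r$ as in {\rm(2)}, the image of $\reg_p$ is contained in $H^1_f(K,H^{2r-1}(\ol V,\qp(r)))$.
\item[(4)] For every projective smooth variety $V$ over $\bQ$ and every $z \in \CH^r(V)_\htriv$, the localization of $\reg_p(z)$ at $\ell$ lies in $H^1_f(\bQ_\ell,H^{2r-1}(\ol V,\qp(r)))$.
\end{enumerate}
\end{thm}

\noindent
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(4) are known. The new one is (4)$\Rightarrow$(1). Letting $\ell$ vary, we obtain:

\begin{cor}\label{cor:BK}
Fix $p$. The $p$-adic regulators of all homologically trivial cycles on all projective smooth varieties over number fields lie in $H^1_f$ if and only if $\MW(\ell,p)$ holds for every $\ell$. In particular, the Bloch-Kato conjecture implies the monodromy-weight conjecture.
\end{cor}

\noindent
Two other conjectural statements imply the monodromy-weight conjecture for the same reason (Corollary \ref{cor:others}). One is the conjecture on the extension of cycles to regular models which underlies the height pairing of Beilinson and Bloch. The other is the inclusion, in the central twist, of the cohomology of $p$-adic \'etale Tate twists into the finite part (the $p$-adic point conjecture).

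Theorem \ref{thm:main} is deduced from two unconditional results. The first constructs cycles. Let $W \subset V$ be a closed immersion of projective smooth varieties over $F$, of dimensions $d-c$ and $d$ with $c\ge 1$, and put $U:=V-W$. The Gysin sequence gives extensions of Galois representations
\begin{equation}\label{eq:ext}
0 \lra C^i \lra H^i(\ol U,\qp) \lra B^i \lra 0,
\end{equation}
where $C^i$ is the cokernel of the Gysin map to $H^i(\ol V,\qp)$, and $B^i$ is the kernel of the Gysin map to $H^{i+1}(\ol V,\qp)$. Let $e_i \in H^1(F,\Hom(B^i,C^i))$ be the class of \eqref{eq:ext}. For $\sigma$ in the symmetric group $\fS_n$, let $\varGamma_\sigma \subset W^n \times V^n$ be the graph of the inclusion $W^n \to V^n$ followed by the permutation $\sigma$ of the factors.

\begin{thm}[{\bf \S\ref{sect:cycle}}]\label{thm:cycle}
Let $F$ be a number field or a finite extension of $\bQ_\ell$. There are $n \ge 1$ and integers $a_\sigma$ {\rm(}$\sigma \in \fS_n${\rm)}, depending only on the ranks of the Gysin maps, with the following properties.
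\begin{enumerate}
\item[(1)] The cycle $z_{W,V}:=\sum_\sigma a_\sigma[\varGamma_\sigma] \in \CH^{nd}(W^n \times V^n)$ is homologically trivial.
\item[(2)] For each $i$ there is a $G_F$-equivariant linear map
\[ \rho_i : H^{2nd-1}(\ol W{}^n \times \ol V{}^n,\qp(nd)) \lra \Hom(B^i,C^i) \]
which carries $\reg_p(z_{W,V})$ to $e_i$.
\end{enumerate}
\end{thm}

\noindent
The graph of $W \to V$ is not itself homologically trivial, and the usual way to correct it uses projectors whose algebraicity is a standard conjecture. We use instead a relation among the permutations of a tensor power of the image of the Gysin map. Relations of this kind, applied to the diagonal, are the basis of the theory of finite-dimensional motives \cite{Ki}, and the passage between cycles and extensions goes back to \cite{J2} \S9. The point here is that such a relation kills the cohomology class of the cycle and retains the whole of $e_i$.

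The second result is one half of the monodromy-weight conjecture, for suitable affine varieties. Here $D(-)_w$ denotes the weight $w$ part of the Weil-Deligne representation.

\begin{thm}[{\bf \S\ref{sect:affine}}]\label{thm:half}
Let $X$ be a projective strictly semistable scheme of relative dimension $d \ge 1$ over the integer ring of a finite extension of $\bQ_\ell$. Let $Z \subset X$ be a hyperplane section which is transversal to all strata of the special fiber, and let $U$ be the generic fiber of $X-Z$. Then
\[ N^j : D(H^d(\ol U,\qp))_{d+j} \lra D(H^d(\ol U,\qp))_{d-j} \]
is surjective for every $j \ge 0$.
\end{thm}

\noindent
This is a short consequence of the weight spectral sequence and the affine Lefschetz theorem on the special fiber. These tools are applied to such pairs for another purpose in \cite{SS}. The closest reduction of the monodromy-weight conjecture known to us is that of Esnault and Kerz \cite{EK}, who for $\ell \ne p$ use semistable Lefschetz pencils to reduce it to a property of a perverse sheaf on the projective line.

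The two results combine as follows. If $\reg_p(z_{W,V})$ is in the finite part, then \eqref{eq:ext} splits compatibly with $N$ and the weights. The primitive cohomology of $V$ then inherits the surjectivity in Theorem \ref{thm:half}, and Poincar\'e duality turns surjectivity into bijectivity.

We stress that none of the conditions in Theorem \ref{thm:main} is proved here. The equivalence is between statements about all varieties: to treat a given $V$, we use cycles on products of $V$ with a hyperplane section. We assert no converse for higher $K$-groups.

The sections are arranged in the following way. In \S\ref{sect:weight} we relate the finite part with the monodromy operator and recall the known implications. Theorems \ref{thm:half} and \ref{thm:cycle} are proved in \S\ref{sect:affine} and \S\ref{sect:cycle}. In \S\ref{sect:descent} we replace a semistable scheme by one defined over a number field, and in \S\ref{sect:proof} we prove Theorem \ref{thm:main} and give its applications.

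\section*{\bf Notation}

For a field $F$ we fix an algebraic closure $\ol F$ and write $G_F$ for the absolute Galois group. Varieties are pure-dimensional but need not be geometrically connected. We put $\ol V:=V \otimes_F \ol F$ and often write $H^i(\ol V)$ for the \'etale cohomology $H^i(\ol V,\qp)$. A representation is a continuous representation on a finite-dimensional $\qp$-vector space, and Galois cohomology is continuous.

The letter $K$ denotes a finite extension of $\bQ_\ell$, with integer ring $O_K$, prime element $\pi$, residue field $k$ of cardinality $q$, inertia group $I_K$ and maximal absolutely unramified subfield $K_0$. For a representation $M$ of $G_K$,
\[ H^1_f(K,M):=\begin{cases} \Ker\big(H^1(K,M) \to H^1(I_K,M)\big) & (\ell \ne p), \\
\Ker\big(H^1(K,M) \to H^1(K,M \otimes_\qp B_\crys)\big) & (\ell=p). \end{cases} \]
This subspace is functorial in $M$, and a class lies in it if and only if it does so after restriction to a finite extension of $K$. Over a number field, $H^1_f$ is defined by these conditions at all finite places.

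A flat $O_K$-scheme $X$ of finite type and pure relative dimension $d$ is {\it strictly semistable} if it is regular, its special fiber $Y$ is reduced, and each intersection of $m+1$ distinct irreducible components of $Y$ is empty or smooth of pure dimension $d-m$. These intersections are the {\it strata}, and $Y^{(m)}$ denotes their disjoint union for a given $m \ge 0$.

\section{\bf Weights and the finite part}\label{sect:weight}

A representation $M$ of $G_K$ is {\it semistable} if $I_K$ acts unipotently when $\ell \ne p$, and if it is semistable in the sense of Fontaine when $\ell=p$. Semistable representations are stable under subquotients, tensor products and duals. To such an $M$ we attach a $\ol\bQ_p$-vector space $D(M)$ with operators $\varPhi$ and $N$.
\begin{itemize}
\item If $\ell \ne p$, then $D(M):=M \otimes \ol\bQ_p$. The operator $\varPhi$ is a fixed lift of the geometric Frobenius, and $N$ is the logarithm of a fixed generator of the maximal pro-$p$ quotient of $I_K$.
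\item If $\ell=p$ and $q=p^a$, then $D(M):=D_\st(M) \otimes_{K_0} \ol\bQ_p$ for a fixed embedding of $K_0$. We put $\varPhi:=\varphi^a$, and $N$ is the monodromy operator.
\end{itemize}
In both cases $D$ is an exact tensor functor and $N\varPhi=q\varPhi N$. We say that $M$ has {\it integral weights} if every eigenvalue of $\varPhi$ is a $q$-Weil number of some weight $w \in \bZ$. The generalized eigenspaces then give a grading $D(M)=\bigoplus_w D(M)_w$, and $N$ is homogeneous of degree $-2$.

\begin{defn}\label{def:pure}
A representation $M$ is {\it monodromy-pure of weight $i$} if, after a finite extension of $K$, it is semistable with integral weights and
\[ N^j : D(M)_{i+j} \lra D(M)_{i-j} \]
is bijective for every $j \ge 0$.
\end{defn}

\noindent
This says that the monodromy filtration is the weight filtration shifted by $i$ (\cite{D3} \S\S1.6--1.7). It is independent of the choices and insensitive to finite extensions of $K$. It passes to direct sums and direct summands, and the twist $M(r)$ is then monodromy-pure of weight $i-2r$.

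\begin{lem}\label{lem:split}
Let $0 \to C \to E \to B \to 0$ be an exact sequence of semistable representations with integral weights, whose class lies in $H^1_f(K,\Hom(B,C))$. Then $D(E) \to D(B)$ has a linear section which commutes with $N$ and preserves the grading.
\end{lem}

\begin{proof}
Let $E' \subset \Hom(B,E)$ be the inverse image of $\qp \cdot \id_B$. The class in question is that of the extension
\[ 0 \lra \Hom(B,C) \lra E' \lra \qp \lra 0. \]
If $\ell \ne p$, the hypothesis says that $1$ lifts to an $I_K$-invariant element of $E'$. If $\ell=p$, it says that $1$ lifts to an element of
\[ (E' \otimes B_\crys)^{G_K} \subset \Hom_{K_0}(D_\st(B),D_\st(E))^{N=0}. \]
In either case we obtain a linear section $s$ of $D(E) \to D(B)$ commuting with $N$. Since $N$ and the projection are homogeneous, the component of $s$ of degree $0$ is again a section commuting with $N$.
\end{proof}

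For a representation $M$, the Euler factor is formed from the action of $\varPhi$ on
\[ M_f:=M^{I_K} \;\; (\ell \ne p), \qquad M_f:=D_\crys(M) \;\; (\ell=p). \]
Condition (2) of Theorem \ref{thm:main} thus means that $1$ is not an eigenvalue of $\varPhi$ on $H^{2r-1}(\ol V,\qp(r))_f$. We recall the known implications.

\begin{prop}\label{prop:known}
Let $V$ be projective smooth over $K$, and put $M:=H^{2r-1}(\ol V,\qp(r))$.
\begin{enumerate}
\item[(1)] If $M$ is monodromy-pure of weight $-1$, then $1$ is not an eigenvalue of $\varPhi$ on $M_f$.
\item[(2)] If $1$ is not an eigenvalue of $\varPhi$ on $M_f$, then the image of $\reg_p$ lies in $H^1_f(K,M)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) After a finite extension of $K$, the space $M_f$ maps injectively to the kernel of $N$ on $D(M)$. By purity this kernel has weights $\le -1$.

(2) Poincar\'e duality and the hard Lefschetz theorem give $M^*(1) \simeq M$. Suppose $\ell \ne p$. Then $H^0(K,M)=0$, so $H^2(K,M)=0$ by local duality, and $H^1(K,M)=0$ by the Euler characteristic formula. Suppose $\ell=p$. The image of $\reg_p$ lies in $H^1_g(K,M)$ (\cite{Ne} Theorem 3.1, \cite{NN} Theorem B). By \cite{BK} Proposition 3.8 and Corollary 3.8.4, the quotient $H^1_g(K,M)/H^1_f(K,M)$ is dual to the cokernel of $1-\varphi$ on $D_\crys(M^*(1))$, which is zero.
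\end{proof}

\section{\bf Monodromy on the complement of a hyperplane section}\label{sect:affine}

In this section we prove Theorem \ref{thm:half}.

\begin{set}\label{set:pair}
Let $X$ be a strictly semistable closed subscheme of a projective space over $O_K$, of relative dimension $d \ge 1$, with special fiber $Y$. Let $Z$ be its intersection with a hyperplane over $O_K$ whose reduction meets every stratum of $Y$ transversally. Put
\[ V:=X_K, \quad W:=Z_K, \quad U:=V-W, \quad Y_\circ:=Y-Z_k. \]
Let $Y_\circ^{(m)}$ be the inverse image of $Y_\circ$ in $Y^{(m)}$.
\end{set}

\noindent
Near a point of $Z_k$, the scheme $X$ is \'etale over
\[ \Spec\big(O_K[t_0,\dotsc,t_d]/(t_0 \dotsb t_b-\pi)\big) \qquad (b<d) \]
with $Z$ defined by $t_d=0$. In particular $W$ is smooth. Each $Y_\circ^{(m)}$ is smooth and {\it affine} of dimension $d-m$.

For a smooth variety $T$ over $k$, we write $H^s(T)$ for the \'etale cohomology of $\ol T$ if $\ell \ne p$, and for the rigid cohomology of $T$ if $\ell=p$. In both cases we extend scalars to $\ol\bQ_p$. The following is the weight spectral sequence, in the form that we need.

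\begin{prop}\label{prop:ss}
The representations $H^n(\ol U)$ are semistable, and there is a $\varPhi$-equivariant spectral sequence
\[ E_1^{a,b}=\bigoplus_{\substack{0 \le j \le m \\ m-2j=a}} H^{a+b-m}(Y_\circ^{(m)})(-j) \ \Longrightarrow \ D(H^{a+b}(\ol U)). \]
It carries an endomorphism $\nu$ of bidegree $(2,-2)$ with the following properties.
\begin{enumerate}
\item[(1)] On $E_1$, the map $\nu$ sends the summand with index $(m,j)$ to the summand with index $(m,j-1)$ by a nonzero multiple of the identity if $j \ge 1$, and kills it if $j=0$.
\item[(2)] If $F^\bullet$ is the filtration on the abutment, then $N(F^a) \subset F^{a+2}$, and $N$ induces $\nu$ on $E_\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $\ell \ne p$, and let $R\varPsi$ be the nearby cycle functor. By \cite{RZ} and \cite{Sai} \S2.2, inertia acts unipotently on $R\varPsi\qp$, and the graded pieces of its monodromy filtration are
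\[ \gr_{-a}R\varPsi\qp \simeq \bigoplus_{\substack{0 \le j \le m \\ m-2j=a}} \qp(-j)_{\ol Y{}^{(m)}}[-m], \]
with $N$ acting as in (1). Restricting to $\ol Y_\circ$ and taking cohomology, we get the required spectral sequence with abutment $H^*(\ol Y_\circ,R\varPsi\qp)$.

It remains to identify this group with $H^*(\ol U)$. Let $u:U \to V$ and $\iota:\ol Y_\circ \to \ol Y$ be the open immersions. Since $X$ is proper, it suffices to see that the natural morphism
\[ R\varPsi Ru_*\qp \lra R\iota_*\iota^*R\varPsi\qp \]
is an isomorphism. This is a local question along $Z_k$, so we may take $X=X' \times \bA^1$ and $Z=X' \times \{0\}$. By smooth base change, $R\varPsi\qp$ is the pull-back of the complex $\varPsi'$ of nearby cycles of $X'$. Both sides receive a morphism from $R\varPsi\qp$. By relative purity for a smooth pair (\cite{SGA4} XVI \S3), both cones are $\varPsi'(-1)[-1]$, placed on $Z_{\ol k}$, and in both cases the identification is given by the Kummer class of the coordinate on $\bA^1$. This proves the claim.

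Suppose $\ell=p$. Give $Y$ the log structure induced by the divisor $Y \cup Z$ on $X$, and let $H^n_{\sf HK}$ be its Hyodo-Kato cohomology, with coefficients in $K_0$. We use three results.
\begin{enumerate}
\item[(a)] The representation $H^n(\ol U)$ is semistable, and $D_\st(H^n(\ol U)) \simeq H^n_{\sf HK}$ as $(\varphi,N)$-modules. This is the semistable comparison theorem with a horizontal divisor (\cite{Be2} \S3.3; see also \cite{Ya}, \cite{CN} \S5).
\item[(b)] As a $(\varphi,N)$-module, $H^n_{\sf HK}$ is isomorphic to the log rigid cohomology of the strictly semistable log scheme $Y_\circ$ over $(W(k),1 \mapsto 0)$ (\cite{EY} \S4; cf.\ \cite{GK} \S5).
\item[(c)] The log rigid cohomology of a strictly semistable log scheme, proper or not, is computed by a Steenbrink complex. Its weight filtration gives the spectral sequence of the statement, in terms of the ordinary rigid cohomology of the strata, and its shift endomorphism induces $N$ (\cite{GK} \S5).
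\end{enumerate}
Together they give the assertion. The normalizations of $N$ in these references differ by nonzero scalars, which does not affect it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
The variety $Y_\circ^{(m)}$ is the complement of a smooth divisor in a projective smooth variety. By the Gysin sequence and the Weil conjectures (\cite{D3}, \cite{KM}; cf.\ \cite{Ch}), the space $H^s(Y_\circ^{(m)})$ has integral weights $\ge s$. Hence $H^d(\ol U)$ has integral weights.

Let $E_r^{[n]}$ be the part of $E_r$ of total degree $n$, so that
\[ E_1^{[n]}=\bigoplus_{m \ge 0}\ \bigoplus_{j=0}^m \ H^{n-m}(Y_\circ^{(m)})(-j). \]
Since $Y_\circ^{(m)}$ is smooth and affine of dimension $d-m$, we have $E_1^{[n]}=0$ for $n>d$. For $\ell \ne p$ this is Artin's theorem. For $\ell=p$ it holds because rigid cohomology is then computed by the Monsky-Washnitzer complex, which has length $d-m$. Consequently $E_\infty^{[d]}$ is a quotient of $E_1^{[d]}$, compatibly with $\nu$ and the weights.

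Fix $h \ge 0$. We claim that $\nu^h$ maps the weight $d+h$ part of $E_1^{[d]}$ onto the weight $d-h$ part. Take a nonzero element $x$ of weight $d-h$ in the summand with index $(m,j)$. That summand has weights $\ge d-m+2j$, so $h \le m-2j$, and therefore $j+h \le m$. The summand with index $(m,j+h)$ is thus present, and $\nu^h$ maps it isomorphically onto the one containing $x$. This proves the claim.

Put $D:=D(H^d(\ol U))$. We have shown that
\[ N^h : \gr_F^a D_{d+h} \lra \gr_F^{a+2h} D_{d-h} \]
is surjective for every $a$. The filtration is finite, so descending induction on $a$ gives $N^h(F^aD_{d+h})=F^{a+2h}D_{d-h}$. Taking $a$ sufficiently negative completes the proof.
\end{proof}

\section{\bf Cycles attached to a Gysin sequence}\label{sect:cycle}

In this section we prove Theorem \ref{thm:cycle}, whose notation we keep. Let $\cD$ be the bounded constructible derived category of $\qp$-sheaves on $\Spec(F)$ (\cite{Ek}, \cite{BS}). It is a rigid tensor category with internal homomorphisms $\uHom$, and its heart is the category of representations of $G_F$. For a variety $T$ we put $R(T):=Rh_*\qp \in \cD$, where $h$ is the structure morphism.

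Let $M \in \cD$, and let $x:\qp \to M$ be a morphism which is zero on cohomology. Then $x$ factors uniquely through $\tau_{\le -1}M$, and so defines a class
\[ \delta(x) \in \Hom_\cD(\qp,H^{-1}(M)[1])=H^1(F,H^{-1}(M)). \]
This construction is functorial in $M$. For $T$ projective smooth, a cycle $z$ of codimension $r$ has a class $\cl(z):\qp \to R(T)(r)[2r]$ in continuous \'etale cohomology \cite{J1}. If $z$ is homologically trivial, then $\reg_p(z)=\delta(\cl(z))$ by definition.

Put $M_W:=R(W)(-c)[-2c]$ and $M_V:=R(V)$. The Gysin morphism $g$ fits into a distinguished triangle
\[ M_W \overset{g}\lra M_V \lra R(U) \lra M_W[1]. \]
Let $I^i \subset H^i(\ol V)$ be the image of $H^i(g)$, and put $I:=\bigoplus_i I^i$. Define objects of $\cD$ by
\[ \bB:=\bigoplus_i B^i[-i-1], \qquad \bfC:=\bigoplus_i C^i[-i], \qquad \bI:=\bigoplus_i I^i[-i]. \]

\begin{lem}\label{lem:diag}
There are isomorphisms $M_W \simeq \bB \oplus \bI$ and $M_V \simeq \bfC \oplus \bI$ under which $g=e \oplus \id_\bI$, where $e:\bB \to \bfC$ is zero on cohomology. Regard $e$ as a morphism $\qp \to \uHom(\bB,\bfC)$. Then the components of
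\[ \delta(e) \in \bigoplus_i H^1(F,\Hom(B^i,C^i)) \]
are the classes $e_i$, up to sign.
\end{lem}

\begin{proof}
We first show that the kernel and the image of $H^i(g)$ have $G_F$-stable complements. Choose ample line bundles on $V$ and $W$. Poincar\'e duality and the Lefschetz decomposition give $G_F$-equivariant bilinear forms on their cohomology groups, with values in Tate twists of $\qp$. Under an embedding $\ol F \to \bC$, these forms come from polarizations of rational Hodge structures, and the kernel and the image of $H^i(g)$ come from sub-Hodge structures. The forms are therefore non-degenerate on these subspaces, and the orthogonal complements will do.

By the hard Lefschetz theorem and Deligne's criterion \cite{D1}, each of $M_W$ and $M_V$ is the direct sum of its shifted cohomology objects. Hence we may write $M_W=\bB \oplus \bI$ and $M_V=\bfC \oplus \bI$ so that
\[ g=\begin{pmatrix} e' & v \\ u & \theta \end{pmatrix}, \]
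where $e'$, $u$ and $v$ are zero on cohomology and $\theta$ is the identity on cohomology. Then $\theta$ is an isomorphism. Row and column operations, which induce the identity on cohomology, bring $g$ to the form $e \oplus \id_\bI$ with $e:=e'-v\theta^{-1}u$.

It follows that $R(U)$ is a cone of $e$, and that \eqref{eq:ext} comes from its long exact cohomology sequence. The class of this extension is, up to sign, the component $B^i[-i-1] \to C^i[-i]$ of $e$, which is the $i$-th component of $\delta(e)$.
\end{proof}

We let $\fS_n$ act on the graded vector space $I^{\otimes n}$ with the Koszul sign rule. This action commutes with $G_F$. For $a=\sum_\sigma a_\sigma\sigma \in \bZ[\fS_n]$, put
\[ a':=\sum_{\sigma(1)=1} a_\sigma\,\sigma, \qquad a'':=\sum_{\sigma(1)=1} a_\sigma\,\sigma^{-1}. \]
We view these as elements of $\bZ[\fS_{n-1}]$, where $\fS_{n-1}$ permutes $\{2,\dotsc,n\}$.

\begin{lem}\label{lem:relation}
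There exist $n \ge 1$ and $a \in \bZ[\fS_n]$, depending only on the dimensions of the $I^i$, such that
\begin{enumerate}
\item[(1)] $a$ acts as zero on $I^{\otimes n}$, and
\item[(2)] $\tr(a''a' \,|\, J) \ne 0$ for some homogeneous component $J$ of $I^{\otimes (n-1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a homogeneous basis of $I$. In the induced basis of $I^{\otimes n}$, each $\sigma$ acts by a signed permutation matrix. We get a ring homomorphism from $\bZ[\fS_n]$ to the integer matrices of size $(\dim I)^n$. It is injective for $n=0$, and it is not injective when $n!>(\dim I)^{2n}$. Let $n$ be the least integer for which it is not injective, and let $a$ be a nonzero element of the kernel. The kernel is an ideal, so after multiplying by a permutation we may assume $a_{\id} \ne 0$.

Then $a' \ne 0$. By the minimality of $n$, the element $a'$ acts non-trivially on $I^{\otimes (n-1)}$, hence on some homogeneous component $J$. Signed permutation matrices are orthogonal, so the matrix of $a''$ on $J$ is the transpose of that of $a'$. Thus $\tr(a''a' \,|\, J)$ is the sum of the squares of the entries of a nonzero integer matrix.
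\end{proof}

\begin{rem}
If the even and odd parts of $I$ have dimensions $s_+$ and $s_-$, then $n=(s_++1)(s_-+1)$, and one may take for $a$ the Young symmetrizer of the rectangle with $s_++1$ rows and $s_-+1$ columns {\rm(\cite{BR})}. We do not need this description.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
Take $n$, $a$ and $J$ as in Lemma \ref{lem:relation}, and put $z:=\sum_\sigma a_\sigma[\varGamma_\sigma]$. The K\"unneth formula and Poincar\'e duality give an isomorphism
\[ R(W^n \times V^n)(nd)[2nd] \simeq \uHom(M_W^{\otimes n},M_V^{\otimes n}). \]
Under it, the class of the graph $\varGamma_{\id}$ is the Gysin morphism of $W^n \to V^n$, namely $g^{\otimes n}$. We have $\varGamma_\sigma=(\id \times \sigma)_*\varGamma_{\id}$, and $\sigma_*$ acts on $R(V^n)=M_V^{\otimes n}$ through the symmetry of the tensor product. Therefore
\begin{equation}\label{eq:class}
\cl(z)=a \circ g^{\otimes n} : M_W^{\otimes n} \lra M_V^{\otimes n}.
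\end{equation}
On cohomology, $g^{\otimes n}$ has image $I^{\otimes n}$, which is killed by $a$. Hence $z$ is homologically trivial. This proves (1).

For (2), use the decompositions of Lemma \ref{lem:diag}. The morphism $g^{\otimes n}$ sends the direct summand $\bB \otimes \bI^{\otimes(n-1)}$ of $M_W^{\otimes n}$ to the direct summand $\bfC \otimes \bI^{\otimes(n-1)}$ of $M_V^{\otimes n}$ by $e \otimes \id$. A permutation $\sigma$ moves the latter to the summand in which $\bfC$ occupies the position $\sigma(1)$. Hence the component of \eqref{eq:class} between these two summands is
\[ e \otimes a' : \bB \otimes \bI^{\otimes(n-1)} \lra \bfC \otimes \bI^{\otimes(n-1)}. \]

Let $\bJ$ be the direct summand of $\bI^{\otimes(n-1)}$ corresponding to $J$. It is a shift of $J$ and is stable under $\fS_{n-1}$. By Lemma \ref{lem:relation}\,(2) we can define a linear form
\[ \lambda : \End(J) \lra \qp, \qquad \lambda(\psi):=\tr(a''\psi \,|\, J)\big/\tr(a''a' \,|\, J). \]
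It is $G_F$-invariant because $a''$ commutes with $G_F$, and $\lambda(a')=1$. Define a morphism $\rho$ in $\cD$ as the composite
\begin{align*}
\rho : \uHom(M_W^{\otimes n},M_V^{\otimes n}) &\lra \uHom(\bB \otimes \bJ,\bfC \otimes \bJ) \\
& \ \simeq \ \uHom(\bB,\bfC) \otimes \End(J) \xrightarrow{\ \id \otimes \lambda\ } \uHom(\bB,\bfC),
\end{align*}
where the first arrow is the projection to a direct summand. The computation above shows that $\rho \circ \cl(z)=e$. By the functoriality of $\delta$, the $G_F$-equivariant map
\[ H^{-1}(\rho) : H^{2nd-1}(\ol W{}^n \times \ol V{}^n,\qp(nd)) \lra \bigoplus_i \Hom(B^i,C^i) \]
carries $\reg_p(z)$ to $\delta(e)$. By Lemma \ref{lem:diag}, its $i$-th component, with a suitable sign, is the required map $\rho_i$.
\end{proof}

\section{\bf Descent to number fields}\label{sect:descent}

The two lemmas of this section are standard. They allow us to use condition (4) of Theorem \ref{thm:main} in place of condition (3).

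\begin{lem}\label{lem:fiber}
Let $X$ and $X'$ be projective strictly semistable over $O_K$, with isomorphic special fibers. Then $H^i(\ol{X_K})$ is monodromy-pure of weight $i$ if and only if $H^i(\ol{X'_K})$ is.
\end{lem}

\begin{proof}
Let $Y$ be the common special fiber. Consider the weight spectral sequence of $X$, that is, the spectral sequence of Proposition \ref{prop:ss} with $Y$ in place of $Y_\circ$ and with abutment $D(H^*(\ol{X_K}))$. For $\ell \ne p$ see \cite{RZ} and \cite{Sai} \S2.2, and for $\ell=p$ see \cite{Mo}, \cite{Na} and \cite{Ts}. By these references, the differential $d_1$ is a signed sum of pull-back and Gysin maps between the $Y^{(m)}$. So $E_2$ and $\nu$ depend only on $Y$.

The term $E_1^{a,b}$ is pure of weight $b$. Hence the spectral sequence degenerates at $E_2$, and $N^j:D(H^i)_{i+j} \to D(H^i)_{i-j}$ is identified with $\nu^j:E_2^{-j,i+j} \to E_2^{j,i-j}$.
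\end{proof}

\begin{lem}\label{lem:approx}
Let $X \subset \bP^t_{O_K}$ be a strictly semistable closed subscheme. There exist a number field $F$, a place $v$ of $F$ with $F_v=K$, and a closed subscheme $X' \subset \bP^t$ flat over the local ring $O_{F,v}$, such that $X' \otimes O_K$ is strictly semistable and has the same special fiber as $X$.
\end{lem}

\begin{proof}
By Krasner's lemma, $K$ is the completion of a number field at some place. Let $R$ be the henselization of the corresponding local ring. It is an excellent henselian discrete valuation ring with completion $O_K$.

The scheme $X$ defines an $O_K$-point of a Hilbert scheme of $\bP^t$, which is of finite type over $\bZ$. By Greenberg's approximation theorem \cite{Gr}, there is an $R$-point congruent to it modulo $\pi^2$. This point is defined over $O_{F,v}$ for some number field $F \subset R[1/\ell]$, and then $F_v=K$. Let $X'$ be the corresponding flat closed subscheme, and put $X'':=X' \otimes O_K$.

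The schemes $X''$ and $X$ agree modulo $\pi^2$. At a closed point of their common special fiber, their local rings have the same dimension by flatness. They also have the same cotangent space, since $\pi^2$ lies in the square of the maximal ideal. So $X''$ is regular at these points, and hence everywhere by properness. The remaining conditions for strict semistability concern only the special fiber.
\end{proof}

\section{\bf Proof of the main result}\label{sect:proof}

We first show that a single cycle controls the primitive cohomology of the middle degree.

\begin{thm}\label{thm:single}
In Setting {\rm\ref{set:pair}}, let $z_{W,V}$ be the cycle of Theorem {\rm\ref{thm:cycle}}. If $\reg_p(z_{W,V})$ lies in the finite part, then the primitive part of $H^d(\ol V)$ is monodromy-pure of weight $d$.
\end{thm}

\begin{proof}
Let $L$ be the hyperplane class, and let $P \subset H^d(\ol V)$ be the primitive part. By the weak Lefschetz theorem, the image of the Gysin map to $H^d(\ol V)$ is $L \cdot H^{d-2}(\ol V)(-1)$. The hard Lefschetz theorem then gives $C^d \simeq P$, so that \eqref{eq:ext} reads
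\[ 0 \lra P \lra H^d(\ol U) \lra B^d \lra 0. \]
Its terms are semistable with integral weights, by \S\ref{sect:affine}. Its class $e_d$ is the image of $\reg_p(z_{W,V})$ under the equivariant map $\rho_d$, so it lies in $H^1_f(K,\Hom(B^d,P))$. By Lemma \ref{lem:split}, $D(P)$ is a direct summand of $D(H^d(\ol U))$ as a graded vector space with the operator $N$. Theorem \ref{thm:half} now shows that
\[ N^j : D(P)_{d+j} \lra D(P)_{d-j} \]
is surjective for every $j \ge 0$. The cup product is non-degenerate on $P$, whence $P^* \simeq P(d)$. The two spaces therefore have the same dimension, and $N^j$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are Proposition \ref{prop:known}. The implication (3)$\Rightarrow$(4) holds because $\reg_p$ commutes with extension of the base field.

Assume (4). We prove $\MW(\ell,p)$ by induction on the dimension $d$, for all finite extensions $K$ of $\bQ_\ell$ simultaneously. The case $d=0$ is clear, so let $d \ge 1$.

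{\it Step 1: choice of a model.} Let a proper smooth variety of dimension $d$ over $K$ be given. We are free to enlarge $K$ and to treat each component separately. By de Jong's theorem (\cite{dJ} Theorem 6.5), after a finite extension of $K$ the variety is dominated by the generic fiber of a projective strictly semistable scheme $X$ of relative dimension $d$. Its cohomology is a direct summand of that of $X_K$, by the trace map. It thus suffices to treat $X_K$.

Embed $X$ in a projective space. By Bertini's theorem, after an unramified extension of $K$ there is a hyperplane over $k$ which is transversal to all strata of the special fiber. By Lemmas \ref{lem:fiber} and \ref{lem:approx}, we may replace $X$ by a scheme with the same special fiber which is defined over $O_{F,v}$, where $F$ is a number field with $F_v=K$. Lift the hyperplane to $O_{F,v}$. We are now in Setting \ref{set:pair}, and the pair $W \subset V$ is the base change of a pair $W_0 \subset V_0$ of projective smooth varieties over $F$.

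{\it Step 2: the primitive part.} The cycle $z_{W,V}$ is the base change of the homologically trivial cycle $z_0:=z_{W_0,V_0}$ on $T:=W_0^n \times_F V_0^n$, where the powers are taken over $F$. Regard $T$ as a projective smooth variety over $\bQ$. Then $T \otimes_\bQ \ol\bQ$ is the disjoint union of the conjugates of $\ol T$, so $z_0$ is still homologically trivial. By (4), the regulator of $z_0$ over $\bQ$ lies in the finite part at $\ell$. Hence so does its restriction to $G_K$, which is the regulator of the pull-back of $z_0$ to $T \otimes_\bQ K$.

The variety $W^n \times V^n=T \otimes_F K$ is open and closed in $T \otimes_\bQ K$. Projecting to its cohomology, we find that $\reg_p(z_{W,V})$ lies in the finite part. By Theorem \ref{thm:single}, the primitive part $P$ of $H^d(\ol V)$ is monodromy-pure of weight $d$.

{\it Step 3: the remaining cohomology.} Let $i<d$. The hard Lefschetz isomorphism $L^{d-i}$ on $H^i(\ol V)$ factors through the restriction map to $H^i(\ol W)$. So $H^i(\ol V)$ is a direct summand of $H^i(\ol W)$, and it is monodromy-pure of weight $i$ by the induction hypothesis. Finally we have
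\[ H^{2d-i}(\ol V) \simeq H^i(\ol V)(i-d) \quad (i<d), \qquad H^d(\ol V) \simeq P \oplus H^{d-2}(\ol V)(-1). \]
Thus $H^i(\ol V)$ is monodromy-pure of weight $i$ for every $i$. This completes the induction and the proof of Theorem \ref{thm:main}.
\end{proof}

Corollary \ref{cor:BK} follows from (1)$\Rightarrow$(3) and (4)$\Rightarrow$(1), applied to every $\ell$.

We close with the two applications announced in the introduction. Suppose $\ell=p$, and let $X$ be projective strictly semistable over $O_K$. Let $\fT_n(r)_X$ be the $p$-adic \'etale Tate twists of \cite{S1}. Following \cite{S2} \S9, we write
\[ \varPhi^{2r-1,r}(X) \subset H^1(K,H^{2r-1}(\ol{X_K},\qp(r))) \]
for the subspace obtained, by restriction to $X_K$ and the Hochschild-Serre spectral sequence, from the elements of $\qp \otimes \varprojlim_n H^{2r}(X,\fT_n(r)_X)$ which vanish on $\ol{X_K}$.

\begin{cor}\label{cor:others}
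Each of the following conditions implies $\MW(\ell,p)$, if it holds for all $r$ and for all projective strictly semistable schemes $X$ over the integer rings of all finite extensions $K$ of $\bQ_\ell$.
\begin{enumerate}
\item[(1)] {\rm(}The case $\ell \ne p$; cf.\ \cite{Be1} {\rm\S2.2}, \cite{Bl}.{\rm)} Every $z \in \CH^r(X_K)_\htriv$ has a nonzero multiple which extends to a cycle on $X$ with trivial class in $H^{2r}(\ol Y,\qp(r))$, where $Y$ is the special fiber.
\item[(2)] {\rm(}The case $\ell=p$.{\rm)} The space $\varPhi^{2r-1,r}(X)$ is contained in the finite part.
\end{enumerate}
\end{cor}

\begin{proof}
We verify condition (3) of Theorem \ref{thm:main}. We may assume that $V=X_K$ with $X$ projective strictly semistable. Indeed, after a finite extension of $K$, de Jong's theorem provides such an $X$ and a generically finite surjection $h:X_K \to V$ for each component of $V$. The map $\reg_p$ commutes with $h^*$, and $h^*$ is split injective on cohomology.

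In case (1), let $K'$ be the maximal unramified extension of $K$. By proper base change, the extended cycle has trivial class in $H^{2r}(X \otimes O_{K'},\qp(r))$. So $z$ has trivial class in $H^{2r}(V_{K'},\qp(r))$, and $\reg_p(z)$ vanishes on $I_K$.

In case (2), the closure of $z$ in $X$ has cycle classes in $H^{2r}(X,\fT_n(r)_X)$ which extend the usual ones on $V$ (\cite{S1} \S5.1). With supports, these classes are determined by their restrictions to the generic points of the closure ({\it loc.\ cit.} \S4.4), so they are compatible as $n$ varies. Hence $\reg_p(z) \in \varPhi^{2r-1,r}(X)$.
\end{proof}

\begin{rem}
For $r \le p-2$, Sato deduces the inclusion in Corollary {\rm\ref{cor:others}\,(2)} from the monodromy-weight conjecture {\rm(\cite{S2} Theorem 9.1)}. The corollary shows that an unconditional version of that theorem for all twists would prove the conjecture.
\end{rem}

\end{document}
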